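# Optimal skew product theorems for finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We raise the exponent in the Skew Product Theorem of Gill, Lifshitz, Pyber and Szabó from $3/2$ to the optimal value $2$, and we settle their two growth conjectures. The Asymmetric Growth Conjecture holds in all finite simple groups. The Fast Growth Conjecture holds in groups of Lie type but fails in alternating groups, where we determine the correct exponent.

## 1. Introduction

Simple groups are finite and non-abelian, subsets are non-empty, and logarithms are natural. For $A,B\subseteq G$ put
$$\Pi(B,A)=\max_{g\in G}|BA^g|=\max_{g\in G}|BgA|.$$

### Previous results

Let $G$ be simple. Gill, Lifshitz, Pyber and Szabó proved two theorems.

* **Covering** [GLPS, Theorem 1.3]. For every $\delta>0$ there is $M$ such that any $M$ subsets of size at least $|G|^\delta$ have conjugates whose product is $G$.
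* **Skew Product Theorem** [GLPS, Theorem 1.6]. Either $\Pi(A,A)\ge |A|^{3/2-\varepsilon}$, or $G$ is a product of $M(\varepsilon)$ conjugates of $A$.

Lifshitz [Lif] completed the proof of the Liebeck–Nikolov–Shalev conjecture. He showed that some product of $k$ conjugates of $A$ has size at least $\min(|A|^{ck},|G|)$, for an unspecified absolute $c>0$.

Near-maximal growth in all ranks was known only under normality assumptions. Liebeck, Schul and Shalev [LSS] proved $|AB|\ge(|A||B|)^{1-\varepsilon}$ for normal subsets of size at most $|G|^{\delta(\varepsilon)}$. Dona, Maróti and Pyber [DMP] considered the case where only one set is normal; see the remark below.

Two conjectures were posed in [GLPS, Conjectures 1.13 and 1.14].

* **Asymmetric Growth.** If $|B|\le|G|^{1-\delta}$, then $\Pi(B,A)\ge|B||A|^{\varepsilon}$ for some $\varepsilon=\varepsilon(\delta)>0$.
* **Fast Growth.** For every $\varepsilon>0$ there is $\delta>0$ such that $|A|,|B|\le|G|^{\delta}$ implies $\Pi(B,A)\ge|B||A|^{1-\varepsilon}$.

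The first was known for normal $A$ [GPSS] and for groups of Lie type [Lif], and was open for alternating groups. For arbitrary sets, the second was known in bounded rank [GLPS].

### New results

**Theorem 1 (optimal Skew Product Theorem).** *For every $\varepsilon>0$ there are $\delta>0$ and $M$ such that, in every simple group $G$:*

1. *if $|A|,|B|\le|G|^\delta$, then $\Pi(B,A)\ge(|A||B|)^{1-\varepsilon}$;*
2. *for every $A$, either $|AA^g|\ge|A|^{2-\varepsilon}$ for some $g$, or $G$ is a product of $M$ conjugates of $A$.*

**Theorem 2 (Fast Growth in Lie type).** *There is an absolute constant $C$ such that, if $G$ is simple of Lie type and $|A|,|B|\le|G|^\delta$, then*
$$\Pi(B,A)\ge|B||A|^{1-C\sqrt\delta}.$$

For $A,B\subseteq \mathrm{Alt}(n)$ with $|A|\ge2$, put
$$a=\log|A|,\qquad b=\log\max(|A|,|B|),\qquad \theta(A,B)=\frac{\log(n^2/b)}{\log(n^2/a)}.$$
Since $\log 2\le a\le b\le n\log n$, we have $\frac12-o(1)\le\theta\le1$ as $n\to\infty$.

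**Theorem 3 (the exponent in alternating groups).** *Let $G=\mathrm{Alt}(n)$.*

1. *For every $\varepsilon>0$ there is $\delta>0$, independent of $n$, such that $|A|\ge2$ and $|A|,|B|\le|G|^\delta$ imply $\Pi(B,A)\ge|B||A|^{\theta(A,B)-\varepsilon}$.*
2. *Let $B_r$ be the set of even permutations that are products of at most $r$ transpositions. For even integers $2\le\ell\le r\le n/\log n$, the normal sets $A=B_\ell$ and $B=B_r$ have size $|G|^{o(1)}$ and satisfy $\Pi(B,A)\le|B||A|^{\theta(A,B)+o(1)}$.*

Taking $\ell=2$ and $r\sim n/\log n$ disproves Fast Growth in alternating groups. The best uniform exponent there is $\frac12-\varepsilon$.

**Theorem 4 (Asymmetric Growth).** *There is an absolute $c>0$ such that, for every simple group $G$ and all $A,B\subseteq G$ with $|B|=|G|^\beta$,*
$$\Pi(B,A)\ge|B||A|^{c(1-\beta)}.$$

The new case of Theorem 4 is that of alternating groups. The linear dependence on $1-\beta$ is optimal, as $A=G$ shows.

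We also obtain the optimal constant in Lifshitz's growth theorem for products that remain small.

**Corollary 5.** *For every $\varepsilon>0$ there is $\delta>0$ such that, if $\prod_i|A_i|\le|G|^\delta$, then for suitable $g_i$*
$$|A_1^{g_1}\cdots A_k^{g_k}|\ge\Big(\prod_i|A_i|\Big)^{c-\varepsilon}.$$
*Here $c=1$ for groups of Lie type and $c=\frac12$ for alternating groups. Both values are optimal.*

**Remark.** Theorem 1.1 of [DMP] asserts Fast Growth for normal $A$ in all simple groups. Theorem 3(2) shows that its alternating case is incorrect. The error is in the upper bound of Proposition 2.3 of the arXiv version, which for a 3-cycle would give $n(n-1)(n-2)/3\le n^{2+2\varepsilon}$. The proof of the exponent $3/2$ in [GLPS] invokes that theorem. None of the results used below depends on it.

Section 2 treats groups of Lie type by linear algebra. For alternating groups we prove an entropic Plünnecke inequality for random conjugates, valid in every finite group (Section 3). It reduces the problem to estimating the entropy of a long product of random conjugates (Section 4).

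## 2. Groups of Lie type

### 2.1 A second moment bound

For $B\subseteq G$ define $\rho_B(x)=\Pr(bx^g\in B)$, where $b\in B$ and $g\in G$ are uniform and independent. This is a class function with $\sum_x\rho_B(x)=|B|$. In particular,
$$\rho_B(x)\le|B|/|x^G|.\tag{2.1}$$
The next lemma is the second moment bound of [GLPS, Lif].

**Lemma 2.1.** *We have $\Pi(B,A)\ge|A||B|/\Lambda$, where $\Lambda=\sum_{x\in G}\rho_A(x)\rho_B(x)$.*

*Proof.* Choose $a,a'\in A$, $b,b'\in B$ and $g\in G$ uniformly and independently. Then
$$\Pr(bga=b'ga')=\mathbb E\,\rho_B(aa'^{-1})/|B|.$$
Also $\Pr(aa'^{-1}=x)=\Pr(a'x^{a'}\in A)/|A|$, whose average over the class of $x$ is $\rho_A(x)/|A|$. So the displayed probability equals $\Lambda/(|A||B|)$. For each fixed $g$, it is at least $1/|BgA|$ by Cauchy–Schwarz. ∎

### 2.2 Classical groups

Let $G$ be the simple quotient of $\tilde G=\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$, where $V=F^n$ and $n\ge30$. Put $q=|F|$, so that $q$ is a square in the unitary case and $|G|\le q^{n^2}$. We may assume that the bilinear or Hermitian form is non-degenerate. Let $I$ be the full isometry group, with $I=\mathrm{GL}(V)$ in the linear case.

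Put $M=V\oplus V^*$ in the linear case and $M=V$ otherwise. Call a vector of $M$ *pure* if it lies in $V$ or $V^*$. Groups act on the right.

**Lemma 2.2.** *Let $w_1,\dots,w_j$ be linearly independent pure vectors, and let $g\in\tilde G$ be uniform. Given $w_1g,\dots,w_{j-1}g$, the vector $w_jg$ takes any particular value with probability at most $q^{-(n-2j-4)}$.*

*Proof.* It suffices to bound from below the orbit of $w_j$ under the pointwise stabiliser of the earlier vectors.

In the linear case we may suppose $w_j\in V$. Choose $\phi\in V^*$ with $\phi(w_j)=1$ that vanishes on the earlier vectors lying in $V$. At least $q^{n-j}$ vectors $u\in V$ are annihilated by $\phi$ and by the earlier vectors lying in $V^*$. For each such $u$, the map $v\mapsto v+\phi(v)u$ lies in the stabiliser and sends $w_j$ to $w_j+u$.

In the other cases, embed $\langle w_1,\dots,w_j\rangle$ in a non-degenerate subspace $N$ of dimension at most $2j$. By the standard counts, $N^\perp$ contains at least $q^{n-2j-2}$ singular vectors $u$, including zero. By Witt's lemma, for each such $u$ some isometry fixes the earlier vectors and sends $w_j$ to $w_j+u$. Finally, $[I:\tilde G]\le q^2$. ∎

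For $x\in G$ with lift $\tilde x\in\tilde G$, let $s(x)=\min_{\lambda\in F}\operatorname{rank}_V(\tilde x-\lambda)$. The following estimate is of a standard kind.

**Lemma 2.3.** *We have $|x^G|\ge|G|^{s(x)/(40n)}$.*

*Proof.* Let $s=s(x)\ge1$ and $r=\lceil s/20\rceil$. We claim that there are linearly independent vectors $v_1,v_1\tilde x,\dots,v_r,v_r\tilde x$ in $V$.

Suppose a greedy choice stops after $i<r$ pairs, spanning $W$. Then $v\tilde x\in Fv+W$ for every $v$ in a complement of $W$. A linear map for which every non-zero vector is an eigenvector is scalar, so some $\tilde x-\lambda$ maps this complement into $W$. Hence $s\le4i<s$, a contradiction.

If $g$ centralises $x$ modulo scalars, there is $\mu\in F^*$ with $(v_i\tilde x)g=\mu(v_ig)\tilde x$ for all $i$. By Lemma 2.2, this has probability at most
$$q\cdot q^{-r(n-4r-4)}\le q^{-rn/2}\le q^{-ns/40}.\qquad∎$$

Suppose $s(x)<n/2$. Then a scalar multiple $\hat x$ of $\tilde x$ satisfies $\operatorname{rank}_V(\hat x-1)=s(x)$. When there is a form, the fixed space of $\hat x$ is not totally isotropic, so $\hat x$ is an isometry. Thus $\hat x\in I$ in every case. Put
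$$d(x)=\dim M(\hat x-1)\in\{s(x),2s(x)\}.$$
Then
$$\#\{x: s(x)<n/2,\ d(x)=d\}\le q^{nd}.\tag{2.2}$$
In the linear case, this follows by counting matrices of rank $d/2$. Otherwise, $\hat x-1$ is determined by its image $U$ and an isomorphism $V/U^\perp\to U$. The number of such pairs equals the number of independent $d$-tuples in $V$.

We use **Scott's inequality** [Sc, Theorem 1]: if $H=\langle x_1,\dots,x_m\rangle\le\mathrm{GL}(M)$ and $x_1\cdots x_m=1$, then
$$\sum_i\dim M(x_i-1)\ge\operatorname{codim}M^H+\operatorname{codim}(M^*)^H.$$
The last term equals $\dim\sum_iM(x_i-1)$. For $H\le I$, the two terms on the right are equal, since $M$ is self-dual up to a field automorphism. Hence
$$\dim\sum_iM(x_i-1)\le\tfrac12\sum_i\dim M(x_i-1).\tag{2.3}$$

**Proposition 2.4.** *Let $0<\eta<1/2$ and $|B|\le|G|^{\eta^2}$. If $s(x)<n/2$ and $1\le d=d(x)\le\eta n/2$, then*
$$\rho_B(x)\le (q^{nd})^{-1/2+6\eta}.$$

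*Proof.* Choose $k$ such that $D=2kd$ lies in $[\eta n,2\eta n]$. Let $p$ be the probability that $x_1\cdots x_{2k}=1$, where the $x_i$ are independent uniform conjugates of $x$ and $x^{-1}$ alternately.

Define $Rf(y)=\mathbb E_gf(yx^g)$ on $\ell^2(G)$, and take $f=1_B/\sqrt{|B|}$. The positive semidefinite matrix $(R^*R)^k$ has all diagonal entries equal to $p$, so all its entries are at most $p$. By Cauchy–Schwarz and Jensen's inequality,
$$\rho_B(x)^{2k}=\langle Rf,f\rangle^{2k}\le\langle(R^*R)^kf,f\rangle\le|B|p.\tag{2.4}$$

Lift $x_i$ to $\hat x_i=(\hat x^{\pm1})^{g_i}$, with the $g_i\in\tilde G$ independent and uniform. Let $w_1,\dots,w_d$ be a basis of pure vectors for $M(\hat x-1)=M(\hat x^{-1}-1)$.

If $x_1\cdots x_{2k}=1$, then $\hat x_1\cdots\hat x_{2k}$ is scalar. It fixes a non-zero vector because $D<n$, so it is the identity. By (2.3), the $D$ vectors $w_lg_i$ then span a space of dimension at most $kd$. If we reveal them one at a time, at least $kd$ must lie in the span of their predecessors.

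By Lemma 2.2, each does so with conditional probability at most $q^{D-(n-2d-4)}$. Since $2d\le D$ and $D\ge2$,
$$p\le2^Dq^{-kd(n-D-2d-4)}\le q^{-kd(n-5D)}\le q^{-kdn(1-10\eta)}.$$
Also $|B|\le q^{\eta^2n^2}\le q^{2\eta kdn}$. Substitute these bounds in (2.4). ∎

### 2.3 Proof of Theorem 2

Put $\eta=\sqrt\delta$. By taking $C$ large, we may assume that $\eta$ is smaller than any given absolute constant. We may also assume $|A|\ge2$, so that $|G|^{\eta^2}\ge2$.

Call $x$ *large* if $|x^G|\ge|G|^{\eta^{3/2}/40}$. The identity contributes $1$ to $\Lambda$. By (2.1), the large elements contribute at most
$$|A||B||G|^{-\eta^{3/2}/40}\le2^{\,2-\eta^{-1/2}/40}\le\eta.$$

In bounded rank, every non-trivial class has size at least $|G|^c$, where $c>0$ depends only on the rank [GPSS, Proposition 2.3]. So if some $x\ne1$ is not large, then $G$ is classical of dimension $n\ge30$. Lemma 2.3 gives $1\le s(x)\le\eta^{3/2}n$. Hence $n\ge\eta^{-3/2}$ and $d(x)\le\eta n/2$.

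Let $\Lambda_d$ be the contribution of these remaining elements with $d(x)=d$, and put $N=q^{nd}$. Proposition 2.4, combined first with $\sum_x\rho_A(x)=|A|$ and then with (2.2), gives
$$\Lambda_d\le|A|N^{-1/2+6\eta},\qquad\Lambda_d\le N^{12\eta}.$$
The geometric mean with weights $26\eta$ and $1-26\eta$ gives $\Lambda_d\le|A|^{26\eta}N^{-\eta}$. Moreover,
$$\sum_{d\ge1}q^{-\eta nd}\le2\cdot2^{-\eta^{-1/2}}\le\eta.$$
In all cases, therefore, $\Lambda\le(1+2\eta)|A|^{26\eta}\le|A|^{29\eta}$. Apply Lemma 2.1. ∎

## 3. An entropic Plünnecke inequality

In this section $G$ is any finite group, and $H$ denotes Shannon entropy. For independent random elements $X,Y$ and an independent uniform $g\in G$, define
$$\Delta(X;Y)=H(XgY\mid g)-H(X).$$
This is non-negative, concave in the law of $Y$, and unchanged when $Y$ is multiplied by a fixed element. If $X$ and $Y$ are uniform on $B$ and $A$, then
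$$\log\Pi(B,A)\ge\log|B|+\Delta(X;Y).\tag{3.1}$$

Let $Y_1,\dots,Y_k$ be copies of $Y$ and let $g_1,\dots,g_k$ be uniform, all independent of one another and of $X$. Write
$$\mathbf Y=(Y_j),\qquad\mathbf g=(g_j),\qquad Z=g_1Y_1\cdots g_kY_k.\tag{3.2}$$

**Lemma 3.1.** *We have*
$$k\,\Delta(X;Y)\ge H(XZ\mid\mathbf g)-H(X)\ge H(Z\mid\mathbf g)-H(X).$$

For abelian groups this is the Kaimanovich–Vershik inequality [KV]. Plünnecke inequalities were used for normal sets in [GPSS, DMP], and we apply the lemma in the same way. Here random conjugation replaces both commutativity and normality.

*Proof.* Put $h=(XgY)^{-1}$. Then $h$ is uniform and independent of $(X,Y)$, and $YhX=g^{-1}$. Thus $(g,XgY)$ and $(h,YhX)$ determine each other. Since
$$H(XgY\mid g)=H(X,Y)-H(X,Y\mid g,XgY),$$
and similarly for $YhX$, we obtain $H(XgY\mid g)=H(YhX\mid h)$. Therefore $\Delta(X;Y)$ equals the conditional mutual information $I(Y;YhX\mid h)$.

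For any independent $W$, the data processing inequality now gives
$$\Delta(XW;Y)=I(Y;YhXW\mid h)\le\Delta(X;Y).$$
Apply this to $W=g_1Y_1\cdots g_{j-1}Y_{j-1}$, with $g_1,\dots,g_{j-1}$ fixed. Averaging and summing over $j$ gives the first inequality. The second follows by conditioning on $X$. ∎

We also record an identity. Put $P_j=g_1Y_1\cdots Y_{j-1}g_j$. The $P_j$ are uniform, mutually independent, and independent of $\mathbf Y$. For $\mathbf y\in G^k$, put $\tau_j=P_jy_jY_j^{-1}P_j^{-1}$. By induction,
$$g_1y_1\cdots g_jy_j=\tau_1\cdots\tau_j\,P_jY_j.\tag{3.3}$$

## 4. Products of random conjugates in alternating groups

In this section $G=\mathrm{Alt}(n)$ and $n$ is large. We write $i^x$ for the image of $i$ under $x$.

**Proposition 4.1.** *For every $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $Y$ be uniform on $A\subseteq G$, and suppose $a=\log|A|>0$. If $T=ka\le\delta n\log n$, then the product (3.2) satisfies*
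$$H(Z\mid\mathbf g)\ge\left(\frac{\log(n^2/T)}{\log(n^2/a)}-\varepsilon\right)T.$$

We first show that relations among random conjugates rarely involve many points.

**Lemma 4.2.** *Let $\tau_1,\dots,\tau_k$ be independent uniform conjugates of arbitrary fixed elements of $G$. Let $u$ be the number of points moved by at least one $\tau_j$. For $n$ larger than an absolute constant and all $v>0$,*
$$\Pr(\tau_1\cdots\tau_k=1,\ u\ge v)\le n^{-v/7}.$$

*Proof.* We may assume $1\le v\le n$. An *arc* of a permutation $x$ is a pair $(i,i^x)$ with $i^x\ne i$. The arcs of any permutation split into three families, each consisting of vertex-disjoint arcs.

Let $\tau$ be a uniform conjugate of an element moving $s$ points. It contains $\ell\ge1$ prescribed disjoint arcs with probability at most
$$\frac{2s^\ell}{n(n-1)\cdots(n-2\ell+1)}\le 2s^\ell(e/n)^{2\ell}\le(15s/n^2)^\ell.\tag{4.1}$$
The factor $2$ accounts for conjugating in $G$ rather than in $\mathrm{Sym}(n)$. In particular, an element moving more than $n/2$ points has class size at least $(n/15)^{n/6}$.

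Put $\pi_j=\tau_1\cdots\tau_j$. Suppose some $\pi_j$ moves more than $n/2$ points, and condition on the process up to the first such $j$. The remaining product has a conjugation-invariant law. So this case contributes at most $(15/n)^{n/6}$ to the probability.

For the other case, let $d_j$ count the points fixed by $\pi_{j-1}$ and moved by $\pi_j$. Let $r_j$ count the points moved by $\pi_{j-1}$ and fixed by $\pi_j$. If $\pi_k=1$, then
$$\sum_jr_j=\sum_jd_j\ge u.\tag{4.2}$$

Condition on a past in which $\pi_{j-1}$ moves at most $n/2$ points. Let $\tau_j$ move $s$ points, and put $z=n/100$. The support of $\tau_j$ is a uniform $s$-set, so Maclaurin's inequality gives $\mathbb E\,2^{-d_j}\le(3/4)^s$.

The number $r_j$ counts the arcs common to $\tau_j$ and $\pi_{j-1}^{-1}$. If $r'$ counts those in one of the three families for $\pi_{j-1}^{-1}$, then (4.1) gives
$$\mathbb E\,z^{r'}=\sum_{\ell\ge0}(z-1)^\ell\,\mathbb E\binom{r'}{\ell}\le\exp\left(z\cdot\frac n2\cdot\frac{15s}{n^2}\right)=e^{0.075s}.$$
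Since $3\cdot0.075<\log(4/3)$, Hölder's inequality yields $\mathbb E\big[(z^{r_j}2^{-d_j})^{1/4}\big]\le1$.

Iterating, we find that
$$\prod_j\mathbf 1\{\pi_{j-1}\text{ moves at most }n/2\text{ points}\}\,(z^{r_j}2^{-d_j})^{1/4}$$
has expectation at most $1$. By (4.2) and Markov's inequality, the second case contributes at most $(n/200)^{-v/4}$. For large $n$, each of the two contributions is at most $\frac12n^{-v/7}$. ∎

### Proof of Proposition 4.1

Fix a small $p>0$, put $\delta=p^2$, and let $n$ be large in terms of $p$.

**Step 1: trajectories.** The *trajectory* of the point $t$ is $\Gamma_t=(t^{P_jY_j})_{j\le k}$. Given $\mathbf g$, the trajectories together determine $\mathbf Y$. Put
$$\kappa_t=H(\Gamma_t\mid\mathbf g,\Gamma_{<t}),\qquad\ell_t=H(\Gamma_t\mid\mathbf g,\Gamma_{<t},Z).$$
The chain rule gives
$$\sum_t\kappa_t=T,\qquad H(Z\mid\mathbf g)=T-\sum_t\ell_t.\tag{4.3}$$

Let $A_{j,t}$ be the set of elements of $A$ that agree with $Y_j$ at $1^{P_j},\dots,(t-1)^{P_j}$. Given $\mathbf g$ and $\Gamma_{<t}$, the tuple $\mathbf Y$ is uniform on $\prod_jA_{j,t}$. Define
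$$\xi_{j,t}=\log\frac{|A_{j,t}|}{|A_{j,t+1}|},\qquad S_t=\sum_j\xi_{j,t}.$$
The conditional probability of the observed $\Gamma_t$ is $e^{-S_t}$, so $\kappa_t=\mathbb ES_t$.

For fixed $t$, the $\xi_{j,t}$ are non-negative, independent and identically distributed, because $\xi_{j,t}$ depends only on $(P_j,Y_j)$. A point has at most $n$ possible images, so
$$\mathbb E\,e^{\xi_{j,t}}\le n.\tag{4.4}$$

Furthermore,
$$\kappa_t=k\,H\big(t^{P_1Y_1}\mid P_1,\,1^{P_1Y_1},\dots,(t-1)^{P_1Y_1}\big).$$
Conditioning reduces entropy, $G$ is $(n-2)$-transitive, and $\kappa_n=0$. Hence $\kappa_t$ is non-increasing. It follows that
$$\kappa_t\le T/t,\qquad\sum_{t>(1-p)n}\ell_t\le2pT.\tag{4.5}$$

**Step 2: the range $t\le pn$.** Given $(\mathbf g,Z)$, let $\mathbf Y'$ be a conditionally independent copy of $\mathbf Y$. Let $E_t$ be the event that the trajectories of $t$ under $\mathbf Y$ and $\mathbf Y'$ differ.

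By (3.3), a tuple $\mathbf y\in A^k$ has product $Z$ exactly when $\tau_1\cdots\tau_k=1$. It changes the trajectory of $t$ exactly when some $\tau_j$ moves $t$. Condition on $\mathbf Y$, apply Lemma 4.2, and take a union bound over the $e^T$ tuples. This gives
$$\Pr\Big(\sum_t1_{E_t}\ge v\Big)\le e^Tn^{-v/7}.$$
Therefore $\mathbb E\sum_t1_{E_t}\le7(T+1)/\log n\le18T/\log n$. Translating $g_1$ on the left shows that $\Pr(E_t)$ does not depend on $t$. Hence
$$\Pr(E_t)\le\varphi:=\frac{18T}{n\log n}\le18p^2.$$

Conditioning additionally on $\mathbf Y'$ does not change $\ell_t$. Outside $E_t$, the trajectory $\Gamma_t$ is then known. On $E_t$, apply Gibbs' inequality, using the law of $\Gamma_t$ given $(\mathbf g,\Gamma_{<t})$ as the reference law. Together with Cauchy–Schwarz, this gives
$$\ell_t\le H(1_{E_t})+\mathbb E[1_{E_t}S_t]\le\frac{36T}{n}+\varphi\kappa_t+\sqrt{\varphi\operatorname{Var}S_t}.$$
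Here we used $H(1_{E_t})\le\varphi\log(e/\varphi)\le2\varphi\log n$.

Splitting at $4\log n$ and using (4.4) gives $\mathbb E\xi_{j,t}^2\le4(\log n)\mathbb E\xi_{j,t}+n^{-2}$. As $k\le T/\log2$, we get $\sum_t\operatorname{Var}S_t\le5T\log n$. Another application of Cauchy–Schwarz yields
$$\sum_{t\le pn}\ell_t\le(36p+18p^2+10\sqrt p)\,T.\tag{4.6}$$

**Step 3: the range $pn<t\le(1-p)n$.** Fix $t$ and omit it from $\xi_{j,t}$, $S_t$ and $\kappa_t$.

For $y_j\in A_{j,t}$, the permutation $\tau_j$ fixes $1,\dots,t-1$. Let $Q_j$ be the average, over $y_j\in A_{j,t}$, of its permutation matrix on $\{t,\dots,n\}$. The $Q_j$ are independent doubly stochastic matrices with $Q_j(t,t)=e^{-\xi_j}$.

By (3.3), the conditional probability of the observed endpoint $t^Z$, given $(\mathbf g,\Gamma_{<t})$, is $(Q_1\cdots Q_k)(t,t)$. Each of $Z$ and $\Gamma_t$ determines this endpoint. Thus
$$\kappa-\ell_t\ge H(t^Z\mid\mathbf g,\Gamma_{<t})=-\mathbb E\log (Q_1\cdots Q_k)(t,t).\tag{4.7}$$

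If $h\in G$ fixes $1,\dots,t$, then replacing $P_j$ by $hP_j$ preserves $\xi_j$ and conjugates $Q_j$. Consequently,
$$\mathbb E[Q_j(i,t)\mid\xi_j]=\frac{1-e^{-\xi_j}}{n-t}\qquad(i>t).$$
So the quantities $x_j=\mathbb E[(Q_1\cdots Q_j)(t,t)\mid\xi_1,\dots,\xi_k]$ satisfy
$$x_0=1,\qquad x_j=x_{j-1}e^{-\xi_j}+\frac{(1-x_{j-1})(1-e^{-\xi_j})}{n-t}.$$
In particular, $x_{j-1}\ge\exp(-\sum_{i<j}\xi_i)$, so $1-x_{j-1}\le\sum_{i<j}\xi_i$. It follows that
$$x_k\le e^{-S}+\frac{W}{n-t},\qquad\text{where } W=\sum_{i<j}\xi_i\xi_j\ \text{ and }\ \mathbb EW\le\kappa^2.$$

Put
$$L=\log\frac{p^3n^2}{T},\qquad L'=\log\frac{n^2}{pa}.$$
Then $\frac12\log n\le L\le L'$. By (4.5), $\kappa\le T/(pn)$, so $e^L\kappa/(n-t)\le p$ and $\kappa/L\le2p$.

For $w\ge0$ we have $e^{-S}+w\le e^{-\min(S,L)}(1+e^Lw)$. Hence (4.7) and Jensen's inequality give
$$\kappa-\ell_t\ge-\mathbb E\log x_k\ge\mathbb E\min(S,L)-p\kappa.\tag{4.8}$$

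Let $\kappa'=k\,\mathbb E\min(\xi_1,L)\le\kappa$. For $u_j\in[0,1]$ we have $\min(1,\sum u_j)\ge1-\prod(1-u_j)$. Taking $u_j=\min(\xi_j,L)/L$ and using independence,
$$\mathbb E\min(S,L)\ge L(1-e^{-\kappa'/L})\ge\kappa'-p\kappa.$$
Next, $\min(\xi_1,L)\ge(L/L')\min(\xi_1,L')$, and (4.4) gives $\mathbb E(\xi_1-L')_+\le ne^{-L'}$. Therefore
$$\kappa'\ge\frac L{L'}\kappa-kne^{-L'}=\frac L{L'}\kappa-\frac{pT}n.$$
Substituting in (4.8), we obtain
$$\ell_t\le\Big(1-\frac L{L'}+2p\Big)\kappa_t+\frac{pT}n.\tag{4.9}$$

**Conclusion.** By (4.3), (4.5), (4.6) and (4.9),
$$H(Z\mid\mathbf g)\ge(L/L'-70\sqrt p)\,T.$$
For fixed $p$, the ratio $L/L'$ differs from $\log(n^2/T)/\log(n^2/a)$ by $o(1)$, uniformly in $a$ and $T$. Choose $p$ small and then $n_0$ large. ∎

## 5. Proofs of Theorems 3 and 1 and Corollary 5

The condition $2\le|A|\le|G|^\delta$ forces $|G|$ to be large when $\delta$ is small. By the classification, we need only consider groups of Lie type and large alternating groups. We may assume $\varepsilon<1$.

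**Proof of Theorem 3(1).** Take $k=\lceil b/(\varepsilon a)\rceil$, so that $b/\varepsilon\le T=ka\le2b/\varepsilon$. For sufficiently small $\delta$, Proposition 4.1 applies. With $X$ and $Y$ uniform on $B$ and $A$, Lemma 3.1 gives
$$\frac{\Delta(X;Y)}a\ge\frac{\log(n^2/T)}{\log(n^2/a)}-2\varepsilon\ge\theta(A,B)-\frac{\log(2/\varepsilon)}{\log(n^2/a)}-2\varepsilon.$$
For large $n$ this is at least $\theta(A,B)-3\varepsilon$. Apply (3.1) and rescale $\varepsilon$. ∎

**Proof of Theorem 3(2).** The number $e_j$ of permutations of transposition length $j$ is the $j$-th elementary symmetric function of $1,\dots,n-1$. Hence
$$(j+1)e_{j+1}\le e_1e_j\le n^2e_j/2.\tag{5.1}$$
Since $B_rB_\ell^g\subseteq B_{r+\ell}$ and $e_r\le|B_r|$, we have
$$\Pi(B_r,B_\ell)\le|B_r|\sum_{i=0}^{\ell}\Big(\frac{n^2}{2r}\Big)^i\le|B_r|\Big(\frac{n^2}r\Big)^\ell.$$
On the other hand, for even $2\le j\le n/\log n$,
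$$n^{2j}\ge|B_j|\ge e_j\ge\binom{\lfloor n/2\rfloor}{j}\Big(\frac n2\Big)^j\ge\Big(\frac{n^2}{5j}\Big)^j.$$
Thus $j\le\log|B_j|\le2j\log n\le2n$. So both sets have size $|G|^{o(1)}$, and
$$\frac{\log(\Pi(B,A)/|B|)}{\log|A|}\le\frac{\log(n^2/r)}{\log(n^2/(5\ell))}=\theta(A,B)+o(1).\qquad∎$$

**Proof of Theorem 1.** In Lie type, part (1) follows from Theorem 2. Let $G=\mathrm{Alt}(n)$. If $|A|\le|B|^\varepsilon$, then $\Pi(B,A)\ge|B|\ge(|A||B|)^{1-\varepsilon}$. Otherwise $b\le a/\varepsilon$, so $\theta(A,B)=1-o(1)$, and Theorem 3(1) applies.

For part (2), apply part (1) with $\varepsilon/2$ when $|A|\le|G|^\delta$. For larger $A$, apply the covering theorem of [GLPS] stated in the introduction. ∎

**Proof of Corollary 5.** Apply Theorem 2 or Theorem 3(1) successively, taking $B$ to be the partial product. The value $1$ is clearly optimal.

In $\mathrm{Alt}(n)$, take every $A_i=B_2$ and $2k=r\sim n/\log n$. Then $\prod_i|A_i|=n^{(2+o(1))r}=|G|^{o(1)}$. Every product of conjugates lies in $B_r$. By (5.1),
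$$|B_r|\le(r+1)(n^2/2)^r/r!=n^{(1+o(1))r}.\qquad∎$$

## 6. Asymmetric growth

We use the following published results.

* **(R1)** [LaS, Theorem 1.3]. Fix $\epsilon>0$. For large $m$, if $\sigma\in\mathrm{Sym}(m)$ has at most $m^{1-\epsilon}$ fixed points, then $|\chi(\sigma)|\le\chi(1)^{1-\epsilon/3}$ for every irreducible character $\chi$.
* **(R2)** [LS2, Theorem 1.1]. The sums $\sum_{\chi\in\operatorname{Irr}\mathrm{Sym}(m)}\chi(1)^{-1}$ are bounded.
* **(R3)** [BC, Theorem 1.9, in terms of Shannon entropy]. If $X$ is a random element of $\mathrm{Sym}(n)$ and $J$ is an independent uniform $m$-set, then
$$H(X\mid J,X|_{J^c})\le\frac{\log m!}{\log n!}H(X).$$
* **(R4)** [LS1, Theorem 1.1]. If $N$ is a normal subset of a simple group $G$ and $|N|\ge2$, then $N^r=G$ for some $r=O(\log|G|/\log|N|)$.

Call a random element $Y$ of $\mathrm{Alt}(m)$ *$\gamma$-spread* if it takes any prescribed values on any set $J$ with probability at most $m^{-\gamma|J|}$.

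**Lemma 6.1.** *For every $\gamma\in(0,1)$ there are $c_1,C_1>0$ such that the following holds for large $n$. Let $K=\mathrm{Alt}(J)\le G=\mathrm{Alt}(n)$, where $m=|J|\ge\gamma n$, and let $Y\in K$ be $\gamma$-spread. Then every independent random $X\in G$ satisfies*
$$\Delta(X;Y)\ge c_1\big(\log|G|-H(X)-C_1\big).$$

*Proof.* We first prove a variant of [GLPS, Theorem 1.12]. Let $Y'$ be an independent copy of $Y$, and let $f$ be the number of fixed points of $\sigma=Y'Y^{-1}$ in $J$. For $j>f_0:=m^{1-\gamma/2}$,
$$\Pr(f\ge j)\le\binom mjm^{-\gamma j}\le(em^{-\gamma/2})^j.$$

Let $\chi\in\operatorname{Irr}\mathrm{Sym}(m)$. If $f\le f_0$, then (R1) gives $|\chi(\sigma)|/\chi(1)\le\chi(1)^{-\gamma/6}$. We claim that for every $f$,
$$|\chi(\sigma)|/\chi(1)\le\big(m^f/\chi(1)\big)^{\gamma/6}.$$
For $f>m/2$ this is trivial, since $\chi(1)\le\sqrt{m!}$. For $f\le m/2$, restrict $\chi$ to the symmetric group on the support of $\sigma$. By Frobenius reciprocity, each constituent $\psi$ has $\psi(1)\ge\chi(1)/m^f$. Applying (R1) to each $\psi$ proves the claim. Hence
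$$\mathbb E\frac{|\chi(\sigma)|}{\chi(1)}\le\chi(1)^{-\gamma/6}\Big(1+\sum_{j\ge1}(em^{-\gamma/3})^j\Big)\le2\chi(1)^{-\gamma/6}.$$

Form the product (3.2) inside $K$, with $r=\lceil18/\gamma\rceil$ factors. By (3.3), two independent choices of $\mathbf Y$ give the same product with probability $\Pr(\tau_1\cdots\tau_r=1)$. Here the $\tau_j$ are independent $K$-conjugates of copies of $\sigma$. Conjugating in $\mathrm{Sym}(m)$ instead costs a factor of at most $2^r$. By Frobenius' formula and (R2), the probability is therefore at most
$$\frac{2^r}{m!}\sum_\chi\chi(1)^2\big(2\chi(1)^{-\gamma/6}\big)^r=O_\gamma(1/|K|).$$
By Jensen's inequality, $H(Z\mid\mathbf g)\ge\log|K|-C$ for some $C=C(\gamma)$. Writing $\Delta_K$ for $\Delta$ computed in $K$, Lemma 3.1 gives
$$\Delta_K(X';Y)\ge(\log|K|-H(X')-C)/r\tag{6.1}$$
for every independent random $X'\in K$.

Now let $g\in G$ and $h\in K$ be uniform and independent. Then $\Delta(X;Y)=H(XghY\mid g,h)-H(X)$. Both $Xg$ and $XghY$ determine the coset $\omega=XgK$. Condition on $(g,\omega)$, translate this coset to $K$, and apply (6.1). We get
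$$\Delta(X;Y)\ge\big(\log|K|-H(X\mid g,\omega)-C\big)/r.$$
The pair $(g,\omega)$ determines $X^{-1}$ outside the uniform $m$-set $J^{g^{-1}}$. By (R3), $H(X\mid g,\omega)\le\lambda H(X)$, where $\lambda=\log m!/\log n!\ge\gamma/2$. Finally, $\log|K|\ge\lambda\log|G|-\log2$, and the lemma follows. ∎

The next lemma is a form of the density-restoring partition of [GPW].

**Lemma 6.2.** *Let $\gamma\in(0,1)$. The law of any random $W\in\mathrm{Alt}(n)$ is a mixture of translates of $\gamma$-spread laws on subgroups $\mathrm{Alt}(J)$, with*
$$\mathbb E|J|\ge H(W)/\log n-\gamma n-1.$$

*Proof.* Let $\nu$ be the law of $W$, and start with $E$ equal to its support. Choose a set $I$ of largest size for which some assignment $v$ satisfies
$$\nu\{w\in E:w|_I=v\}\ge n^{-\gamma|I|}\nu(E).$$
The empty set always qualifies. Remove this piece from $E$, and repeat until $E$ is empty.

Multiplying a piece on the right by the inverse of one of its members places it in $\mathrm{Alt}(J)$, where $J=I^c$. By maximality of $I$, the resulting conditional law is $\gamma$-spread.

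Let $p_i$ be the mass of the $i$-th piece, and put $r_i=\sum_{j\ge i}p_j$. Then $p_i\ge n^{-\gamma n}r_i$, and
$$\sum_ip_i\log(1/r_i)\le\int_0^1\log(1/x)\,dx=1.$$
So the partition has entropy at most $\gamma n\log n+1$. Each piece has at most $n^{|J|}$ elements. Hence $H(W)\le\gamma n\log n+1+\mathbb E|J|\log n$. ∎

**Proof of Theorem 4.** Put $a=\log|A|$, which we may assume is positive, and $D=\log(|G|/|B|)$. We must show
$$\log\frac{\Pi(B,A)}{|B|}\ge\frac{c\,aD}{\log|G|}.\tag{6.2}$$
Let $D_0$ be a sufficiently large absolute constant.

*Case 1: $D\le D_0$.* Fix $a_0\in A$, and let $N=\bigcup_g(Aa_0^{-1})^g$. For $x\in N$ we have $|Bx\setminus B|\le\Pi(B,A)-|B|$. The function $x\mapsto|Bx\setminus B|$ is subadditive, and its mean over $G$ is $|B|(1-e^{-D})$. By (R4), $N^r=G$ with $r=O(\log|G|/a)$. Hence
$$\Pi(B,A)/|B|\ge1+(1-e^{-D})/r.$$
This proves (6.2), with $c$ depending only on $D_0$.

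In the remaining cases $|G|>e^{D_0}$, so $G$ is of Lie type or is a large alternating group.

*Case 2: $D>D_0$ and $G$ is of Lie type.* Lifshitz [Lif, Theorem 1.4] proved that $|B|<\min(|G|^{1-\epsilon},c|G|)$ implies $|A^gB|\ge|A|^{c\epsilon}|B|$ for some $g$, with $c>0$ absolute. Applying this to $A^{-1}$ and $B^{-1}$ gives (6.2).

*Case 3: $D>D_0$ and $G=\mathrm{Alt}(n)$.* Let $X$ and $Y$ be uniform on $B$ and $A$. By Proposition 4.1, there is an absolute $\delta_0\in(0,1)$ such that $H(Z\mid\mathbf g)\ge ka/3$ whenever $ka\le\delta_0n\log n$. Choose
$$k=\max\big(1,\lfloor\delta_0n\log n/a\rfloor\big)=O(\log|G|/a),\qquad\gamma=\delta_0/24.$$
Then $H(Z\mid\mathbf g)\ge4\gamma n\log n$. When $a>\delta_0n\log n$, this holds because $k=1$ and $H(Z\mid\mathbf g)=a$.

For each $\mathbf g$, apply Lemma 6.2 to the conditional law $Z_{\mathbf g}$ of $Z$. Averaging over $\mathbf g$ and the pieces gives $\mathbb E|J|\ge2\gamma n$. Thus $|J|\ge\gamma n$ with probability at least $\gamma$. By concavity and non-negativity of $\Delta$, Lemma 6.1 gives
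$$\mathbb E_{\mathbf g}\Delta(X;Z_{\mathbf g})\ge\gamma c_1(D-C_1).$$
Since $g_1$ is already uniform, the left side equals $H(XZ\mid\mathbf g)-H(X)$. By Lemma 3.1, it is at most $k\Delta(X;Y)$. Taking $D_0\ge2C_1$, we obtain
$$\Delta(X;Y)\ge\frac{\gamma c_1D}{2k}.$$
Together with (3.1), this proves (6.2). ∎

## References

[BC] A. Bristiel, P. Caputo, *Entropy inequalities for random walks and permutations*, Ann. Inst. Henri Poincaré Probab. Stat. 60 (2024); arXiv:2109.06009.

[DMP] D. Dona, A. Maróti, L. Pyber, *Growth of products of subsets in finite simple groups*, arXiv:2401.12128.

[GLPS] N. Gill, N. Lifshitz, L. Pyber, E. Szabó, *Initiating the proof of the Liebeck–Nikolov–Shalev conjecture*, arXiv:2408.07800.

[GPSS] N. Gill, L. Pyber, I. Short, E. Szabó, *On the product decomposition conjecture for finite simple groups*, Groups Geom. Dyn. 7 (2013), 867–882.

[GPW] M. Göös, T. Pitassi, T. Watson, *Query-to-communication lifting for BPP*, Proc. FOCS 2017.

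[KV] V. A. Kaimanovich, A. M. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983), 457–490.

[LaS] M. Larsen, A. Shalev, *Characters of symmetric groups: sharp bounds and applications*, Invent. Math. 174 (2008), 645–687.

[Lif] N. Lifshitz, *Completing the proof of the Liebeck–Nikolov–Shalev conjecture*, arXiv:2408.10127.

[LS1] M. W. Liebeck, A. Shalev, *Diameters of finite simple groups: sharp bounds and applications*, Ann. of Math. 154 (2001), 383–406.

[LS2] M. W. Liebeck, A. Shalev, *Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks*, J. Algebra 276 (2004), 552–601.

[LSS] M. W. Liebeck, G. Schul, A. Shalev, *Rapid growth in finite simple groups*, Trans. Amer. Math. Soc. 369 (2017), 8765–8779.

[Sc] L. L. Scott, *Matrices and cohomology*, Ann. of Math. 105 (1977), 473–492.
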